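\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\head}[1]{\bigskip\begin{center}\textbf{#1}\end{center}}
\newcommand{\stmt}[1]{\medskip\noindent\textbf{#1}\ }
\newcommand{\done}{\hfill$\square$\medskip}

\begin{document}

\title{\textbf{POLYNOMIAL TIME RECONSTRUCTION FOR CRYO-EM FROM HIGHER ORDER ANGULAR MOMENTS}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In cryo-electron microscopy a three-dimensional structure must be recovered from noisy projections taken in unknown, uniformly distributed directions. We prove that, under smoothed analysis, this can be done in polynomial time and from polynomially many images, at every noise level, provided that the number of radial shells is at least a fixed power of the angular band limit. For data without projection we reach the same conclusion with a single shell and moments of order six, which improves the quasi-polynomial algorithm of Liu and Moitra. The proofs turn moments into the entries of a tree of Clebsch-Gordan matrices, whose orthogonality keeps errors from compounding.

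\begin{itemize}
\item \textbf{AMS Classification:} Primary 68W40; Secondary 62M40, 92C55, 33C55, 60B20
\item \textbf{Key words and Phrases:} Cryo-Electron Microscopy, Orbit Recovery, Spherical Harmonics, Clebsch-Gordan Coefficients, Method of Moments, Smoothed Analysis.
\end{itemize}
\end{abstract}

\head{1. INTRODUCTION}

Let $H_l$ be the space of real spherical harmonics of degree $l$ on the unit sphere $\mathbb{S}^2$. We give the sphere its uniform probability measure $dx$, and write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $L^2(dx)$. Fix an orthonormal basis $Y_{lm}$, $m=1,\dots,2l+1$, of each $H_l$, with $Y_{01}=1$ and $Y_{1i}(x)=\sqrt3\,x_i$. The addition formula reads
\begin{equation}
\sum_m Y_{lm}(x)Y_{lm}(x')=(2l+1)P_l(x\cdot x'),\label{add}
\end{equation}
where $P_l$ is the Legendre polynomial. The space $H_{\le M}=H_0\oplus\dots\oplus H_M$ has dimension $(M+1)^2$ and consists of the restrictions of polynomials of degree at most $M$. By (\ref{add}), its elements satisfy $\|h\|_\infty\le(M+1)\|h\|$. The orthogonal projections onto $H_l$ and $H_{\le M}$ are denoted by $\Pi_l$ and $\Pi_{\le M}$.

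A \emph{structure} with band limit $L$ and $S$ shells is a vector
\[
f=(f_1,\dots,f_S)\in(H_{\le L})^S,\qquad \|f\|^2:=\sum_s\|f_s\|^2 .
\]
Put $x(\varphi)=(\cos\varphi,\sin\varphi,0)$ and draw $g$ from the Haar measure on $SO(3)$. Each function $\varphi\mapsto f_s(gx(\varphi))$ is a trigonometric polynomial of degree at most $L$. Let $\mathcal{P}(g,f)\in\R^{S(2L+1)}$ collect the coefficients of these $S$ functions in the basis $1,\sqrt2\cos m\varphi,\sqrt2\sin m\varphi$. An \emph{image} of $f$ is the random vector
\begin{equation}
y=\mathcal{P}(g,f)+\sigma\xi,\label{model}
\end{equation}
where $\xi$ is standard Gaussian and independent of $g$. The noise level $\sigma$ is known and the rotation $g$ is not observed. The structures $f$ and $f\circ R$ produce images with the same law for every $R\in O(3)$, so an estimate $\widehat f$ is judged by
\[
d(\widehat f,f):=\min_{R\in O(3)}\|\widehat f-f\circ R\| .
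\]

Model (\ref{model}) is the standard idealization of single-particle cryo-electron microscopy (cryo-EM); see Singer (2018) and Bandeira et al.\ (2023). Many copies of a molecule are frozen in random orientations, and each yields one projection of its density. The Fourier transform of a projection is a central slice of the Fourier transform of the density. Adding real and imaginary parts encodes the latter as a real function on $\R^3$, and $f_s$ is the restriction of this function to the sphere of the $s$-th radius. In applications $L$ and $S$ are of the same order, and the noise is often too strong for the orientation of a single image to be estimated.

Kam (1980) proposed to avoid the orientations by working with moments of the images. He showed that second moments determine the harmonic coefficients of each degree $l$ up to an unknown orthogonal matrix. Bandeira et al.\ (2023) related the sample complexity of such problems to invariant theory; for cryo-EM at least of order $\sigma^6$ images are needed as $\sigma\to\infty$. Fan et al.\ (2024) proved, under mild conditions on the shells, that third moments determine a generic structure up to finitely many orbits. These results hold the dimension fixed. They give neither a sample size polynomial in $L$ and $S$ nor an efficient algorithm.

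Efficient algorithms are known for simpler models. Perry et al.\ (2019) treat cyclic shifts, and Moitra and Wein (2019) treat random signals under $SO(2)$, with cryo-EM as a motivating open problem. For $SO(3)$ \emph{without projection}, Bendory et al.\ (2025) recover a generic structure with three shells from its exact third moments. The closest quantitative result is due to Liu and Moitra (2021), again without projection. They adopt smoothed analysis (Spielman and Teng (2004)), in which
\begin{equation}
f=f^0+\delta G,\qquad \|f^0\|\le1,\label{smooth}
\end{equation}
where $f^0$ is arbitrary and unknown and $G$ has independent standard Gaussian harmonic coefficients. Their algorithm takes quasi-polynomial time, because it proceeds in about $\log L$ rounds and each round may multiply the error by a polynomial factor. As far as we know, no polynomial bound was available in their model, and not even a quasi-polynomial one for the projected model (\ref{model}).

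We give polynomial algorithms for both models; in the projected case we assume $S\ge L^\alpha$ for an arbitrary fixed $\alpha>0$. The guiding idea comes from Marinucci (2005). To bound higher moments of the angular bispectrum, he splits contractions of Wigner coefficients into trees and recognizes each tree as part of a unitary change of basis, so that its norm is known exactly however many nodes it has. We use this observation to \emph{invert} moments. We build statistics that form a tree of Clebsch-Gordan matrices, written in unknown orthonormal bases. Since every node has norm one, the bases can be recovered with an error that grows only linearly in $L$. The recursion along the tree is of the kind used by Kakarala (2012) to prove completeness of the bispectrum on compact groups. The main work is to extract such a tree from projected data, and to show that the extraction is well conditioned.

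Section 2 collects the facts we need on moments and couplings. Section 3 states and proves the result for cryo-EM, and Section 4 treats data without projection.

\head{2. MOMENTS AND COUPLINGS}

Matrices carry the operator norm unless the subscript $HS$ indicates the Hilbert-Schmidt norm, and $\succeq$ is the positive semidefinite order. Running time is counted in real arithmetic operations; square roots are allowed, and so are spectral decompositions of symmetric matrices, at cubic cost.

\medskip
a) \emph{Removing the noise.} Let $y=x+\sigma\xi$, where $x$ is a random vector in $\R^d$ with $|x_i|\le b$ and $\xi$ is an independent standard Gaussian vector. If $He_j$ denotes the monic Hermite polynomial, then
\[
\prod_i\sigma^{\nu_i}He_{\nu_i}(y_i/\sigma)
\]
is a polynomial in $y$ and $\sigma$ with expectation $E\prod_ix_i^{\nu_i}$. For $\sum\nu_i\le K$ its second moment is at most $C_K(1+b+\sigma)^{2K}$. By Chebyshev's inequality, averages over $n$ independent copies of $y$ estimate all moments of $x$ of order at most $K$ to within $\zeta$, except with probability
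\begin{equation}
C_K(d+1)^K(1+b+\sigma)^{2K}/(n\zeta^2).\label{cheb}
\end{equation}

b) \emph{Two-point moments.} For a polynomial $u$ in the variables $z_1,\dots,z_S$, let $|u|$ be the sum of the absolute values of its coefficients, and put
\[
u[f](x):=u(f_1(x),\dots,f_S(x)),\qquad [u,v]_l:=\langle\Pi_lu[f],\Pi_lv[f]\rangle .
\]
Note that $u[f]\in H_{\le L\deg u}$. Schur orthogonality and (\ref{add}) give $EY_{lm}(gx)Y_{l'm'}(gx')=\delta_{ll'}\delta_{mm'}P_l(x\cdot x')$. Hence
\[
c_{uv}(\varphi):=E\,u[f](gx(0))\,v[f](gx(\varphi))=\sum_l[u,v]_lP_l(\cos\varphi),
\]
and so
\begin{equation}
[u,v]_l=\frac{2l+1}{2}\int_0^\pi c_{uv}(\varphi)P_l(\cos\varphi)\sin\varphi\,d\varphi .\label{kam}
\end{equation}
For linear $u,v$ this is Kam's formula. In general, each $f_s(gx(\varphi))$ is a linear form in $2L+1$ entries of $\mathcal{P}(g,f)$, with coefficients bounded by $\sqrt2$. Thus $[u,v]_l$ is an explicit linear form in the moments of $\mathcal{P}(g,f)$ of order at most $K=\deg u+\deg v$. The absolute values of its coefficients sum to at most
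\begin{equation}
(2l+1)\bigl(\sqrt2\,(2L+1)\bigr)^K|u|\,|v| .\label{coef}
\end{equation}

c) \emph{The triangle rule.} If $h\in H_{\le M}$ and $h'\in L^2(dx)$, then
\begin{equation}
\Pi_{\le L}(hh')=\Pi_{\le L}\bigl(h\,\Pi_{\le M+L}h'\bigr),\label{tri}
\end{equation}
because $hY\in H_{\le M+L}$ for every $Y\in H_{\le L}$.

\medskip
d) \emph{Clebsch-Gordan matrices.} For $|l-l'|\le\lambda\le l+l'$ there is an isometry $W:H_\lambda\to H_l\otimes H_{l'}$ that commutes with $SO(3)$, unique up to sign. Its entries are the Clebsch-Gordan coefficients in our real bases; see Varshalovich, Moskalev and Khersonskii (1988), Chapter 8. Write $Wh=\sum_mY_{lm}\otimes W_mh$. Then
\begin{equation}
\sum_mW_m^TW_m=I,\qquad \sum_mW_mW_m^T=\frac{2\lambda+1}{2l'+1}\,I ;\label{orth}
\end{equation}
the second identity follows from Schur's lemma by taking traces.

The coupling $H_1\otimes H_l\to H_{l+1}$ is realized by multiplication of functions. Put $c_l=3(l+1)/(2l+3)$, and let $\mathcal{C}_l$ be the $(2l+3)\times3(2l+1)$ matrix
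\[
(\mathcal{C}_l)_{m',(i,m)}:=c_l^{-1/2}\langle Y_{l+1,m'},Y_{1i}Y_{lm}\rangle .
\]
From (\ref{add}) and $(2l+1)tP_l(t)=(l+1)P_{l+1}(t)+lP_{l-1}(t)$ we obtain $\mathcal{C}_l\mathcal{C}_l^T=I$.

\medskip
e) \emph{Trees.} The matrices $\mathcal{C}_0,\dots,\mathcal{C}_{L-1}$ are the nodes of the binary tree that couples $L$ copies of $H_1$, one at a time. Suppose that they are observed in unknown orthonormal bases $b_{lj}=\sum_m(U_l)_{mj}Y_{lm}$, where $U_l$ is orthogonal and $U_0=1$. That is, suppose we have approximations to the matrices
\begin{equation}
T_l:=U_{l+1}^T\,\mathcal{C}_l\,(I_3\otimes U_l),\qquad (T_l)_{j',(i,j)}=c_l^{-1/2}\langle b_{l+1,j'},Y_{1i}b_{lj}\rangle .\label{T}
\end{equation}

\stmt{Lemma 2.1} Assume that $\|\widehat T_l-T_l\|\le\rho\le1/L$ for $0\le l<L$. Define
\[
\widehat U_0:=1,\qquad \widehat U_{l+1}:=\mathcal{C}_l\,(I_3\otimes\widehat U_l)\,\widehat T_l^T .
\]
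Then $\|\widehat U_l-U_l\|\le2L\rho$ for all $l\le L$.

\stmt{Proof} As $\mathcal{C}_l\mathcal{C}_l^T=I$, we have $U_{l+1}=\mathcal{C}_l(I_3\otimes U_l)T_l^T$ and $\|\mathcal{C}_l\|=\|T_l\|=1$. The errors $\epsilon_l=\|\widehat U_l-U_l\|$ therefore satisfy $\epsilon_{l+1}\le(1+\rho)\epsilon_l+\rho$. Hence $\epsilon_l\le(1+\rho)^L-1\le2L\rho$.\done

\head{3. A POLYNOMIAL TIME ALGORITHM FOR CRYO-EM}

Throughout, $\varepsilon\in(0,1)$ is the required accuracy, $\eta\in(0,1)$ is the allowed probability of failure, $\delta\in(0,1)$ is as in (\ref{smooth}), and
\[
\Theta:=\frac{LS}{\delta\eta}.
\]

\stmt{Theorem 3.1} For every $\alpha>0$ there exist constants $K,C,L_0$ and an algorithm with the following property. Let $L\ge L_0$, $S\ge L^\alpha$ and $\sigma\ge0$, and let $f$ be given by (\ref{smooth}). From
\[
n=\bigl\lceil(1+\sigma)^{2K}\Theta^C\varepsilon^{-4}\bigr\rceil
\]
independent images (\ref{model}), the algorithm computes in at most $n\Theta^C$ operations a structure $\widehat f$ such that
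\[
\Pr\{d(\widehat f,f)\le\varepsilon\}\ge1-\eta .
\]
It uses only the empirical moments of the images of order at most $K$.

\stmt{Remark 3.1} The probability refers to the perturbation $G$ and to the images. Nothing is assumed about $f^0$ beyond $\|f^0\|\le1$; in particular it may be symmetric, or zero.

\stmt{Proof} We outline the argument first. Two directions always lie in a common plane, and this is why the quantities $[u,v]_l$ survive the projection even for nonlinear $u$ and $v$. We shall show that monomials of bounded degree in the shells $f_s$, truncated to $H_{\le M}$, span that space with polynomial condition number. To this end we exhibit one structure for which this is true (Lemma 3.1), transfer its determinants to the smoothed structure (Lemma 3.2), and pass from determinants to the least singular value (Lemma 3.3). We can then compute polynomials $q$ for which the low degree parts of the functions $q[f]$ form orthonormal bases of the spaces $H_l$ (Lemma 3.4). The triangle rule disposes of the high degree parts, so that the two-point moments of these polynomials give the matrices (\ref{T}). Lemma 2.1 then identifies the bases.

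We may assume $\alpha\le1$. Below, $C$ is a constant that depends only on $\alpha$ and may change from line to line, and $L$ is sufficiently large in terms of $\alpha$.

\stmt{Lemma 3.1} Fix $\beta\in(0,1]$ and an integer $a\ge1$. There are an integer $k$ and a constant $c>0$, depending only on $\beta$ and $a$, with the following property. For all large $L$ there exist $B\le L^\beta$ functions $u_1,\dots,u_B\in H_{\le L}$ with $\|u_b\|_\infty\le2$ and
\[
\max_{b_1,\dots,b_k}|\langle h,u_{b_1}\cdots u_{b_k}\rangle|\ge\frac cL\|h\|\qquad\text{for all }h\in H_{\le aL}.
\]

\stmt{Proof} Let $M=aL$, $\|h\|=1$ and $\widehat h(w)=\int h(x)e^{iw\cdot x}dx$. The plane wave expansion gives
\[
\widehat h(\rho x')=\sum_li^lj_l(\rho)(\Pi_lh)(x'),\qquad j_l(\rho)=\frac{(-i)^l}{2}\int_{-1}^1P_l(t)e^{i\rho t}dt,
\]
for $x'\in\mathbb{S}^2$, where $j_l$ is the spherical Bessel function. By Plancherel's theorem, $\int_0^\infty j_l^2=\pi/(4l+2)$. The function $\psi=\rho j_l(\rho)$ solves $\psi''+V\psi=0$ with $V=1-l(l+1)/\rho^2$, and it is asymptotic to $\sin(\rho-l\pi/2)$, together with its derivative. So $\psi'^2+V\psi^2$, whose derivative is $V'\psi^2\ge0$, increases to $1$. It follows that $\psi^2\le4/3$ for $\rho\ge2(l+1)$. With $\rho_0=4(M+1)$ we obtain, for $l\le M$,
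\[
\int_0^{\rho_0}j_l^2\ge\frac{\pi}{4(M+1)}-\frac{1}{3(M+1)}\ge\frac{4}{9(M+1)} .
\]
The average of $|\widehat h(\rho x')|^2$ over $\rho\in[0,\rho_0]$ and $x'\in\mathbb{S}^2$ is therefore at least $1/(9(M+1)^2)$. Put $\Lambda=6(M+1)$. Since $\widehat h$ is $1$-Lipschitz, there is a lattice point
\begin{equation}
w\in\Lambda^{-1}\mathbb{Z}^3\quad\text{with}\quad|w|\le5aL,\qquad|\widehat h(w)|\ge1/\Lambda .\label{w}
\end{equation}

Let $d=\lfloor L^{\beta/2}\rfloor$ and $J=\lceil6/\beta\rceil$, so that $d^J>5aL\Lambda$ for large $L$. Expand the coordinates of $\Lambda w$ in base $d$. This writes $w$ as a sum of $3J$ vectors of length at most $5aL$, each of the form $\pm td^je/\Lambda$ with $0\le t<d$, $0\le j<J$ and $e$ a coordinate vector. Divide each of them into $20a$ equal parts. Then $w$ is a sum of $k:=60aJ$ elements of the set
\[
\mathcal{N}:=\{\pm td^je/(20a\Lambda)\}\cap\{w':|w'|\le L/4\},
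\]
which does not depend on $h$ and has at most $6dJ$ elements.

Thus $e^{iw\cdot x}$ is a sum, with coefficients of modulus one, of $2^k$ products of $k$ functions $\cos(w'\cdot x)$ or $\sin(w'\cdot x)$ with $w'\in\mathcal{N}$. By (\ref{w}), one of these products has inner product at least $2^{-k}/\Lambda$ with $h$, in absolute value. Let the $u_b$ be the Taylor polynomials of degree $L$ of these cosines and sines. There are at most $12dJ\le L^\beta$ of them. The uniform error in each is at most $(L/4)^{L+1}/(L+1)!\le(e/4)^{L+1}$, and so the error in a product of $k$ factors is negligible against $2^{-k}/\Lambda$.\done

Call $\mathcal{A}$ a \emph{matrix form of degree $k$} if $\mathcal{A}(x)$ is a real matrix whose entries are homogeneous polynomials of degree $k$ in a real vector $x$. We identify a subspace $E\subset\R^D$ with a matrix whose columns are an orthonormal basis of it, and write $\Pi_E=EE^T$.

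\stmt{Lemma 3.2} Let $\mathcal{A}$ be a matrix form of degree $k$ with $D$ rows, and let $E\subset\R^D$ have dimension $r\ge1$. Suppose that a unit vector $x^*$ satisfies $\|\mathcal{A}(x^*)^Th\|\ge\mu\|h\|$ for all $h\in E$, where $\mu>0$. Let $A=\mathcal{A}(x^0+\delta G)$, with $x^0$ arbitrary and $G$ standard Gaussian. Then, for $t>0$,
\[
\Pr\bigl\{\det(E^TAA^TE)<(\mu\delta^kt^k)^{2r}\bigr\}\le krt .
\]

\stmt{Proof} Let $F$ be the range of $\mathcal{A}(x^*)^TE$, and put $\Phi(x)=\det(E^T\mathcal{A}(x)F)$. This polynomial is homogeneous of degree $kr$, and $|\Phi(x^*)|\ge\mu^r$. Since $FF^T\preceq I$, the determinant in the statement is at least $\Phi(x^0+\delta G)^2$. Write $G=\xi x^*+G^\perp$ and condition on $G^\perp$. Then $\Phi(x^0+\delta G)$ is a polynomial of degree $kr$ in the standard Gaussian variable $\xi$, with leading coefficient $\delta^{kr}\Phi(x^*)$. Except with probability $krt$, the variable $\xi$ is at distance at least $t$ from all its roots.\done

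A lower bound on a determinant still allows a few exponentially small singular values. The next lemma removes them by using many independent blocks. Its proof uses a determinant potential of the kind familiar from online learning (see Abbasi-Yadkori, P\'al and Szepesv\'ari (2011)).

\stmt{Lemma 3.3} Let $\mathcal{A}_1,\dots,\mathcal{A}_{\kappa\tau}$ be matrix forms of degree $k$ with $D$ rows, where $(\tau/4)^\kappa>D$. Assume that the following holds for some $\mu\in(0,1]$.

\smallskip
$(*)$ For every $j$ and every subspace $E\subset\R^D$, there are a subspace $E'\subset E$ with $\dim E'\ge\frac12\dim E$ and a unit vector $x^*$ such that $\|\mathcal{A}_j(x^*)^Th\|\ge\mu\|h\|$ on $E'$.

\smallskip\noindent
Let $A_j=\mathcal{A}_j(x_j^0+\delta G_j)$, with arbitrary $x_j^0$ and independent standard Gaussian $G_j$. Let $\Gamma\ge1$ and $\mu_1=\mu\,(\delta\eta/(kD\kappa\tau))^k$. Outside an event of probability at most $\eta$, the bound $\max_j\|A_j\|\le\Gamma$ implies
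\[
\sum_jA_jA_j^T\succeq\frac14\left(\frac{\mu_1^2}{6\tau\Gamma^2}\right)^{2\kappa}I .
\]

\stmt{Proof} Put $\theta=\mu_1^4/(8\tau\Gamma^2)$ and $\omega=\mu_1^2/(2\theta)$. Then $\omega>1$ and $1+\tau\Gamma^2/\theta\le\omega^2$. Fix $E$, and apply Lemma 3.2 to $E'$ with $t=\eta/(kD\kappa\tau)$. Except with probability $\eta/(\kappa\tau)$,
\begin{equation}
\det\Bigl(I+\frac{A_j^T\Pi_EA_j}{2\theta}\Bigr)\ge\det\Bigl(\frac{E'^TA_jA_j^TE'}{2\theta}\Bigr)\ge\omega^{\frac12\dim E}.\label{gain}
\end{equation}

We construct subspaces $\R^D=Z_0\supset Z_1\supset\dots\supset Z_\kappa$ in $\kappa$ rounds. Round $i$ uses $\tau$ new matrices, which we relabel $A_1,\dots,A_\tau$. On $Z=Z_{i-1}$ consider the operators
\[
Q_j:=\theta I+\sum_{j'\le j}\Pi_ZA_{j'}A_{j'}^T\Pi_Z,\qquad 0\le j\le\tau .
\]
Let $E_j$ be the span of the eigenvectors of $Q_j$ with eigenvalue at most $2\theta$, and set $Z_i=E_\tau$. The dimension of $E_j$ is nonincreasing in $j$. As $E_{j-1}$ is independent of $A_j$, outside an event of probability $\eta$ inequality (\ref{gain}) holds with $E=E_{j-1}$ at every step of every round. Since $Q_{j-1}^{-1}\succeq\Pi_{E_{j-1}}/(2\theta)$, we then have
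\[
\frac{\det Q_j}{\det Q_{j-1}}=\det\bigl(I+A_j^T\Pi_ZQ_{j-1}^{-1}\Pi_ZA_j\bigr)\ge\omega^{\frac12\dim Z_i}.
\]
On the other hand, if all $\|A_j\|\le\Gamma$, then $\det Q_\tau/\det Q_0\le\omega^{2\dim Z_{i-1}}$. Therefore $\dim Z_i\le(4/\tau)\dim Z_{i-1}$, and $Z_\kappa=\{0\}$.

Let $h$ be a unit vector, let $\epsilon^2$ be the sum of $\|A_j^Th\|^2$ over all rounds, and let $d_i$ be the distance from $h$ to $Z_i$. Denote by $h'$ the projection of $h$ onto $Z_{i-1}$. By the definition of $Z_i$,
\[
\sqrt\theta\;\mathrm{dist}(h',Z_i)\le\Bigl(\sum_{j\text{ in round }i}\|A_j^Th'\|^2\Bigr)^{1/2}\le\epsilon+\sqrt\tau\,\Gamma d_{i-1}.
\]
Hence $d_i\le\Gamma_1(d_{i-1}+\epsilon)$, where $\Gamma_1=6\tau\Gamma^2/\mu_1^2\ge2\sqrt{\tau/\theta}\,\Gamma$. From $d_0=0$ and $d_\kappa=1$ we conclude that $1\le2\Gamma_1^\kappa\epsilon$.\done

We now apply these lemmas to the structure $f$. By Markov's inequality,
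\begin{equation}
\|f\|\le\Theta^C\label{norm}
\end{equation}
except with probability $\eta/4$. Fix an integer $a$ depending only on $\alpha$, and take $k$ and $B$ from Lemma 3.1 with $\beta=\alpha/2$. Let $A^{(a)}$ be the matrix with columns
\[
\Pi_{\le aL}(f_{s_1}\cdots f_{s_k}),\qquad 1\le s_1,\dots,s_k\le S .
\]
Put $\tau=\lfloor L^{\alpha/4}\rfloor$ and $\kappa=\lceil16/\alpha\rceil$. For large $L$ we have $(\tau/4)^\kappa>(aL+1)^2$ and $\kappa\tau B\le S$. We may therefore choose $\kappa\tau$ disjoint groups of $B$ shells. The columns of $A^{(a)}$ that involve only the $j$-th group define a matrix form $\mathcal{A}_j$ of degree $k$. Normalizing the vector $(u_1,\dots,u_B)$ of Lemma 3.1 shows that $(*)$ holds, with $E'=E$ and $\mu=L^{-C}$. Under (\ref{norm}) the blocks have norm at most $\Theta^C$. So Lemma 3.3 shows that, outside a further event of probability $\eta/4$,
\begin{equation}
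A^{(a)}(A^{(a)})^T\succeq\Theta^{-C}I\quad\text{on }H_{\le aL}.\label{span}
\end{equation}
We use (\ref{span}) twice. The first time $a=2$, and we call the resulting degree $k_1$. The second time $a=k_1+1$, and we call the degree $k_2$. Set $K=k_1+2k_2$.

The algorithm does not see $A^{(a)}$, but only Gram matrices. The last lemma shows that these suffice.

\stmt{Lemma 3.4} Let $A$ be a $D\times N$ matrix with $AA^T\succeq\gamma^2I$, and let $\Pi$ be an orthogonal projection of rank $r$ in $\R^D$. Suppose we are given $D$, $r$ and symmetric matrices $\Sigma,\Sigma'$ with
\[
\|\Sigma-A^TA\|\le\zeta,\qquad\|\Sigma'-A^T\Pi A\|\le\zeta,\qquad\zeta\le\gamma^2/10 .
\]
Two spectral decompositions then produce an $N\times r$ matrix $X$ with $\|X\|\le2/\gamma$ and $\|AX-b\|\le4\sqrt\zeta/\gamma$, where the columns of $b$ are some orthonormal basis of the range of $\Pi$.

\stmt{Proof} The $D$ largest eigenvalues of $\Sigma$ are at least $0.9\gamma^2$. Let $X_0$ consist of the corresponding orthonormal eigenvectors, each divided by the square root of its eigenvalue. Then $X_0^T\Sigma X_0=I$ and $\|X_0\|^2\le1/(0.9\gamma^2)$. Put $\rho=\zeta/(0.9\gamma^2)\le1/9$. The square matrix $F=AX_0$ satisfies $\|F^TF-I\|\le\rho$, and hence also $\|FF^T-I\|\le\rho$. So $F^T\Pi F$ has $r$ eigenvalues not smaller than $1-\rho$, and $X_0^T\Sigma'X_0$ has $r$ eigenvalues not smaller than $1-2\rho$. Let $X_1$ consist of orthonormal eigenvectors for the $r$ largest eigenvalues of the latter matrix, and put $X=X_0X_1$. Then
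\[
(1-3\rho)I\preceq(AX)^T\Pi(AX)\preceq(AX)^T(AX)\preceq(1+\rho)I .
\]
Thus $\|(I-\Pi)AX\|\le2\sqrt\rho$, and $\Pi AX$ lies within $3\rho$ of the isometry $b$ in its polar decomposition. Finally, $2\sqrt\rho+3\rho\le3\sqrt\rho\le4\sqrt\zeta/\gamma$.\done

We can now describe the algorithm. Assume (\ref{norm}) and both instances of (\ref{span}). Assume also that all moments of $\mathcal{P}(g,f)$ of order at most $K$ have been estimated to within $\zeta$. The value of $\zeta$ is fixed at the end, and no constant depends on it. We write $\approx$ for equality up to an error of norm at most $\Theta^C\sqrt\zeta$. By (\ref{kam}) and (\ref{coef}), we know $[u,v]_l$ to within $\Theta^C\zeta$, simultaneously for all $l\le(k_1+1)L$ and all polynomials with $\deg u+\deg v\le K$ and $|u|,|v|\le\Theta^C$. In particular, $u$ and $v$ may depend on the data.

\medskip
\emph{Step 1: the bases.} The entries of $(A^{(a)})^T\Pi_lA^{(a)}$ are the numbers $[u,v]_l$ for monomials $u,v$, and their sum over $l\le aL$ is $(A^{(a)})^TA^{(a)}$. Apply Lemma 3.4 to $A^{(2)}$ with $\Pi=\Pi_1$, and to $A^{(k_1+1)}$ with $\Pi=\Pi_l$ for $l=1,\dots,L$. Read the columns of the resulting matrices $X$ as coefficients of polynomials. We obtain polynomials $p_i$ of degree $k_1$ and $q_{lj}$ of degree $k_2$, with $|p_i|,|q_{lj}|\le\Theta^C$, such that
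\begin{equation}
\Pi_{\le2L}\,p_i[f]\approx e_i,\qquad\Pi_{\le(k_1+1)L}\,q_{lj}[f]\approx b_{lj}.\label{bases}
\end{equation}
Here $(e_i)$ is an orthonormal basis of $H_1$, and $(b_{lj})_j$ is an orthonormal basis of $H_l$. We also put $q_{01}=1$ and $b_{01}=1$.

There is $R\in O(3)$ with $e_i\circ R=Y_{1i}$ for $i=1,2,3$. Composing $f$ and all the basis functions with $R$ preserves (\ref{bases}), the numbers $[u,v]_l$ and the distance $d$. We may therefore assume that $e_i=Y_{1i}$.

\medskip
\emph{Step 2: the tree.} The function $p_i[f]$ lies in $H_{\le k_1L}$ and is bounded by $\Theta^C$, while $b_{lj}$ lies in $H_{\le L}$ and is bounded by $L+1$. Two applications of (\ref{tri}) and (\ref{bases}) give
\begin{align*}
\Pi_{\le L}\bigl(p_i[f]\,q_{lj}[f]\bigr)&=\Pi_{\le L}\bigl(p_i[f]\;\Pi_{\le(k_1+1)L}\,q_{lj}[f]\bigr)\approx\Pi_{\le L}\bigl(p_i[f]\,b_{lj}\bigr)\\
&=\Pi_{\le L}\bigl(b_{lj}\;\Pi_{\le2L}\,p_i[f]\bigr)\approx\Pi_{\le L}(Y_{1i}b_{lj}).
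\end{align*}
Consequently, for $0\le l<L$,
\[
c_l^{-1/2}\,[\,p_iq_{lj},\,q_{l+1,j'}\,]_{l+1}\approx(T_l)_{j',(i,j)},
\]
with $T_l$ as in (\ref{T}). The left-hand side involves moments of order at most $K$, so we can estimate it. Lemma 2.1 then provides matrices $\widehat U_l\approx U_l$ for all $l\le L$.

\medskip
\emph{Step 3: the structure.} By (\ref{bases}), $[z_s,q_{lj}]_l\approx\langle f_s,b_{lj}\rangle$. Let $w_{slj}$ be our estimate of this number, and return
\[
\widehat f_s:=\sum_{l=0}^L\sum_{m,j}(\widehat U_l)_{mj}\,w_{slj}\,Y_{lm}.
\]
Since $f_s=\sum_{l,j}\langle f_s,b_{lj}\rangle b_{lj}$, we have $\widehat f\approx f$.

\medskip
Take $\zeta=\varepsilon^2\Theta^{-C}$ with $C$ large. Then the smallness assumptions of Lemmas 2.1 and 3.4 hold, and $d(\widehat f,f)\le\varepsilon$. By (\ref{cheb}) and (\ref{norm}), the stated number of images achieves this accuracy in the moments except with probability $\eta/4$. The four exceptional events have total probability at most $\eta$. Forming the empirical moments takes $n\Theta^C$ operations, and everything else is linear algebra in dimension at most $\Theta^C$. This proves Theorem 3.1.\done

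\stmt{Remark 3.2} The two matrices $A^{(a)}$ depend polynomially on $f$, so they have full row rank for Lebesgue almost every $f$. Any $f'$ whose moments of order at most $K$ agree with those of such an $f$ has the same Gram matrices, and hence full row rank as well. Running the algorithm with $\zeta=0$ shows that $d(f',f)=0$. Thus, for $L\ge L_0$ and $S\ge L^\alpha$, moments of an order independent of $L$ determine a generic structure uniquely up to $O(3)$.

\stmt{Remark 3.3} Our value of $K$ is very large, and the theorem is a statement about complexity rather than a practical method. It does not reach the power $\sigma^6$ of the lower bound, and it does not cover a bounded number of shells. We do not know whether either is possible in polynomial time for projected data.

\head{4. RESULTS WITHOUT PROJECTION}

Suppose now that each observation consists of all the harmonic coefficients of a rotated copy of the structure:
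\begin{equation}
y=f\circ g+\sigma\xi\in(H_{\le L})^S .\label{unproj}
\end{equation}
With the smoothing (\ref{smooth}), this is the problem of Liu and Moitra (2021); a complex-valued function corresponds to $S=2$. Here one shell is enough, and the handedness is recovered too.

\stmt{Theorem 4.1} There exist absolute constants $C,L_0$ and an algorithm with the following property. Let $L\ge L_0$, $S\ge1$ and $\sigma\ge0$, and let $f$ be given by (\ref{smooth}). From
\[
n=\bigl\lceil(1+\sigma)^{12}\Theta^C\varepsilon^{-4}\bigr\rceil
\]
independent observations (\ref{unproj}), the algorithm computes in at most $n\Theta^C$ operations a structure $\widehat f$ such that, with probability at least $1-\eta$,
\[
\min_{R\in SO(3)}\|\widehat f-f\circ R\|\le\varepsilon .
\]
It uses only the empirical moments of order at most six.

\stmt{Proof} Constants are now absolute. For $1\le\lambda\le L$, let $A_\lambda$ be the matrix with columns
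\[
v_{ll'}^\lambda(f):=W^T(\Pi_lf_1\otimes\Pi_{l'}f_1)\in H_\lambda .
\]
Here $l$ is even, $l'$ is odd, both are at most $L$, $|l-l'|\le\lambda\le l+l'$, and $W$ is the isometry of Section 2d). We claim that, except with probability $\eta/2$, both (\ref{norm}) and
\begin{equation}
A_\lambda A_\lambda^T\succeq\Theta^{-C}I,\qquad1\le\lambda\le L,\label{span2}
\end{equation}
hold. We verify condition $(*)$ by bounding Gaussian diagrams with the Cauchy-Schwarz inequality and the relations (\ref{orth}), as in Marinucci (2005).

Let $B=\lfloor L^{2/3}\rfloor$, and let $\mathcal{I}$ be a set of $2B$ consecutive integers in $[L/2,L]$. Let $\mathcal{E}$ be the set of pairs $\pi=(l,l')$ in $\mathcal{I}$ with $l$ even, $l'$ odd and $|l-l'|\le\lambda$. All these pairs index columns of $A_\lambda$, and these columns define a matrix form $\mathcal{A}$ of degree two in $(\Pi_lf_1)_{l\in\mathcal{I}}$. Put $\Delta=\min(\lambda,B)$. Then $|\mathcal{E}|\ge B\Delta/2$, and each index belongs to at most $2\Delta$ pairs.

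Fix a subspace $E\subset H_\lambda$ of dimension $r\ge1$. Take independent standard Gaussian vectors $x_l\in H_l$ for $l\in\mathcal{I}$, and put
\[
u_\pi:=\Pi_EW^T(x_l\otimes x_{l'}),\qquad Q:=\frac{1}{|\mathcal{E}|}\sum_{\pi\in\mathcal{E}}u_\pi u_\pi^T .
\]
To keep expectations apart from the subspace $E$, we write them as $\mathbb{E}$ in this computation. We have $\mathbb{E}u_\pi u_\pi^T=\Pi_E$, and we must bound
\[
\chi(\pi,\pi'):=\mathbb{E}\,\langle u_\pi u_\pi^T-\Pi_E,\;u_{\pi'}u_{\pi'}^T-\Pi_E\rangle_{HS}.
\]
There are three cases.

\medskip
a) If $\pi$ and $\pi'$ are disjoint, then $\chi=0$ by independence.

\medskip
b) Suppose that they share exactly one index. By symmetry, let it be $l$. Given $x_l$, the vectors $u_\pi$ and $u_{\pi'}$ are independent centred Gaussian vectors. The conditional covariance of $u_\pi$ is
\[
N_\pi=\sum_{m,m'}x_{lm}x_{lm'}F_m^TF_{m'},\qquad F_m:=W_m\Pi_E .
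\]
By (\ref{orth}), the matrix $\sum_mF_mF_m^T$ has trace $r$ and norm at most $(2\lambda+1)/(2l'+1)\le2$. Wick's formula and the Cauchy-Schwarz inequality give
\[
\mathbb{E}\|N_\pi-\Pi_E\|_{HS}^2\le2\sum_{m,m'}\|F_m^TF_{m'}\|_{HS}^2=2\Bigl\|\sum_mF_mF_m^T\Bigr\|_{HS}^2\le4r .
\]
The same bound holds for $\pi'$. Hence $\chi=\mathbb{E}\langle N_\pi-\Pi_E,N_{\pi'}-\Pi_E\rangle_{HS}\le4r$.

\medskip
c) If $\pi=\pi'$, then $\chi\le\mathbb{E}\|u_\pi\|^4\le3\,\mathbb{E}(\mathrm{tr}\,N_\pi)^2\le9r^2$. Here we used twice that a nonnegative quadratic form $\Phi$ in a centred Gaussian vector satisfies $\mathbb{E}\Phi^2\le3(\mathbb{E}\Phi)^2$.

\medskip
Since $r\le3\lambda$ and $\lambda/\Delta\le L/B$, we obtain for large $L$
\[
\mathbb{E}\|Q-\Pi_E\|_{HS}^2\le\frac{9r^2+16\Delta r}{|\mathcal{E}|}\le r\Bigl(\frac{54L}{B^2}+\frac{32}{B}\Bigr)\le\frac{r}{32}.
\]
By Markov's inequality, some realization $x=(x_l)$ satisfies both $\|Q-\Pi_E\|_{HS}^2\le r/8$ and $\|x\|^2\le12L^2$. For this realization, at least $r/2$ eigenvalues of $Q$ on $E$ are not smaller than $1/2$. On the span $E'$ of their eigenvectors we have $\|\mathcal{A}(x)^Th\|^2\ge\|h\|^2/2$. Thus $(*)$ holds with $x^*=x/\|x\|$ and $\mu=1/(17L^2)$.

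Take $\tau=\lfloor L^{1/4}\rfloor$ and $\kappa=5$. For large $L$ we have $(\tau/4)^\kappa>2L+1$, and $[L/2,L]$ contains $\kappa\tau$ disjoint sets $\mathcal{I}$. Applying Lemma 3.3 for each $\lambda$, with $\eta/(4L)$ in place of $\eta$, proves the claim (\ref{span2}).

Suppose now that all moments of $f\circ g$ of order at most six are known to within $\zeta$, and use $\approx$ as before. An $SO(3)$-invariant polynomial $\Phi$ satisfies $\Phi(f)=\mathbb{E}\Phi(f\circ g)$. So if its degree is at most six and its coefficients are at most $\Theta^C$, we know $\Phi(f)$ to within $\Theta^C\zeta$.

The entries of $A_\lambda^TA_\lambda$ are invariants of degree four. Lemma 3.4, with $\Pi=I$, gives linear combinations $q_{\lambda j}(f)$ of the columns of $A_\lambda$, with coefficients at most $\Theta^C$, such that $q_{\lambda j}(f)\approx b_{\lambda j}$ for an orthonormal basis $(b_{\lambda j})_j$ of $H_\lambda$. Put $q_{01}=b_{01}=1$.

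The determinant of the matrix $(\langle q_{1i}(f),Y_{1m}\rangle)_{i,m}$ is an invariant of degree six, and it is close to $\pm1$. We estimate it, and change the signs of $q_{11}$ and $b_{11}$ if it is negative. Now $b_{1i}\circ R=Y_{1i}$ for some $R\in SO(3)$, and as before we may assume that $R$ is the identity. Then
\[
c_l^{-1/2}\int q_{l+1,j'}(f)\,q_{1i}(f)\,q_{lj}(f)\,dx\approx(T_l)_{j',(i,j)},\qquad\langle f_s,q_{lj}(f)\rangle\approx\langle f_s,b_{lj}\rangle .
\]
The left-hand sides are invariants of degree at most six and at most three, respectively. Lemma 2.1 and Step 3 of Section 3 yield $\widehat f\approx f$. It remains to take $\zeta=\varepsilon^2\Theta^{-C}$ and to apply (\ref{cheb}) with $K=6$.\done

\stmt{Remark 4.1} Frequency marching solves a linear system for the harmonics of one degree, with coefficients computed from the estimates at lower degrees, and so it pays a condition number at each stage. Here each matrix $A_\lambda$ is inverted separately, directly from the moments. The recursion over degrees involves only the matrices $\mathcal{C}_l$ and $T_l$, whose rows are orthonormal. This is what reduces the quasi-polynomial bound to a polynomial one.

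\head{REFERENCES}

\textbf{Abbasi-Yadkori, Y., D. P\'al and C. Szepesv\'ari (2011)} ``Improved Algorithms for Linear Stochastic Bandits'', \emph{Advances in Neural Information Processing Systems}, Vol.~24

\textbf{Bandeira, A.S., B. Blum-Smith, J. Kileel, J. Niles-Weed, A. Perry and A.S. Wein (2023)} ``Estimation under Group Actions: Recovering Orbits from Invariants'', \emph{Applied and Computational Harmonic Analysis}, Vol.~66, pp.~236--319

\textbf{Bendory, T., D. Edidin, J. Katz and S. Kreymer (2025)} ``Orbit Recovery for Spherical Functions'', arXiv preprint

\textbf{Fan, Z., R.R. Lederman, Y. Sun, T. Wang and S. Xu (2024)} ``Maximum Likelihood for High-Noise Group Orbit Estimation and Single-Particle Cryo-EM'', \emph{Annals of Statistics}, Vol.~52, pp.~52--77

\textbf{Kakarala, R. (2012)} ``The Bispectrum as a Source of Phase-Sensitive Invariants for Fourier Descriptors: a Group-Theoretic Approach'', \emph{Journal of Mathematical Imaging and Vision}, Vol.~44, pp.~341--353

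\textbf{Kam, Z. (1980)} ``The Reconstruction of Structure from Electron Micrographs of Randomly Oriented Particles'', \emph{Journal of Theoretical Biology}, Vol.~82, pp.~15--39

\textbf{Liu, A. and A. Moitra (2021)} ``Algorithms from Invariants: Smoothed Analysis of Orbit Recovery over $SO(3)$'', arXiv:2106.02680

\textbf{Marinucci, D. (2005)} ``A Central Limit Theorem and Higher Order Results for the Angular Bispectrum'', arXiv preprint; published in \emph{Probability Theory and Related Fields}, Vol.~141 (2008), pp.~389--409

\textbf{Moitra, A. and A.S. Wein (2019)} ``Spectral Methods from Tensor Networks'', \emph{Proceedings of the 51st ACM Symposium on Theory of Computing}, pp.~926--937

\textbf{Perry, A., J. Weed, A.S. Bandeira, P. Rigollet and A. Singer (2019)} ``The Sample Complexity of Multireference Alignment'', \emph{SIAM Journal on Mathematics of Data Science}, Vol.~1, pp.~497--517

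\textbf{Singer, A. (2018)} ``Mathematics for Cryo-Electron Microscopy'', \emph{Proceedings of the International Congress of Mathematicians}, Rio de Janeiro

\textbf{Spielman, D.A. and S.-H. Teng (2004)} ``Smoothed Analysis of Algorithms: Why the Simplex Algorithm Usually Takes Polynomial Time'', \emph{Journal of the ACM}, Vol.~51, pp.~385--463

\textbf{Varshalovich, D.A., A.N. Moskalev and V.K. Khersonskii (1988)} \emph{Quantum Theory of Angular Momentum}, World Scientific, Singapore

\end{document}
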